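\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\epsilon}
\newcommand{\cU}{\mathcal U}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\dv}{\,d\mathfrak v}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

\title{Gravitational instantons without Killing fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct simply connected ALF gravitational instantons that have holonomy $SO(4)$ and no Killing fields, not even locally. There is one with second Betti number $n$ for every large $n$, and its end is asymptotic to the quotient of the Taub--NUT metric by the binary dihedral group of order $4n$. Thus an ALF instanton need be neither hyperk\"ahler nor toric, and the circle symmetry of its end need not extend to the interior. The construction resolves the singular point of the Taub--NUT quotient by a ring of Gibbons--Hawking centres, with an Atiyah--Hitchin manifold of the opposite orientation in the middle. The Einstein equation reduces to one scalar equation, in which the negative mass of the Atiyah--Hitchin manifold balances the curvature at the singular point.
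\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}
By a \emph{gravitational instanton} we mean a Ricci-flat Riemannian $4$-manifold that is complete, is not compact, and has its curvature in $L^2$. The known examples come from two reductions of the Einstein equation. The first is special holonomy, which gives the hyperk\"ahler instantons \cite{SZ}. The second is symmetry. For a \emph{toric} instanton, one with an effective isometric action of $T^2$, the equation becomes an integrable system in two variables. This paper shows that there are instantons to which neither reduction applies.

The toric theory has advanced quickly. The Hermitian non-K\"ahler instantons with ALF or AF ends are toric and are classified \cite{BG,Li}. Li and Sun found infinitely many toric instantons that are not Hermitian \cite{LS}. Andersson, Dahl, and Nilsson wrote the toric instantons in closed form \cite{ADNGeroch} and classified those with four fixed points \cite{ADN}. Their list contains a non-Hermitian ALF instanton $g_{\rm ALF}$, found independently by Jones \cite{Jones}. How much of the general classification problem these results cover depends on a basic question: must an instanton that is not locally hyperk\"ahler have a continuous symmetry? To our knowledge, every simply connected instanton found so far is hyperk\"ahler or has two commuting Killing fields. A Killing field is also a hypothesis of the uniqueness theorems of \cite{AADNS} and of the stability results of \cite{OzStab}.

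As in \cite{LS,ADN}, we call an end \emph{ALF} if it has a finite cover that is asymptotic to the end of the Taub--NUT metric. The model has a Killing field of bounded length, and by analogy with the rigidity of black holes one might expect it to extend to the interior. It need not.

\begin{mainthm}\label{thm:A}
For every sufficiently large integer $n$ there is a simply connected gravitational instanton $(M_n,g_n)$ with $b_2(M_n)=n$ and the following properties.
\begin{enumerate}[leftmargin=*,label=\textup{(\alph*)}]
\item Its end is ALF, asymptotic to the quotient of the Taub--NUT metric by the binary dihedral group of order $4n$.
\item No open subset of it carries a non-zero Killing field.
\item Its holonomy group is $SO(4)$, and it is Hermitian for neither orientation.
\end{enumerate}
\end{mainthm}

Theorem~\ref{thm:main} is a more detailed statement. The binary dihedral group acts on the base $\R^3$ of the Taub--NUT metric by rotations, as the group $\Z_3$ does for $g_{\rm ALF}$, and it preserves the bounded Killing field. The theorem leaves the question open for AF ends and for ALF ends whose cross-section is a lens space (Section~\ref{sec:outlook}).

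The construction is suggested by $g_{\rm ALF}$. By its rod vectors \cite{ADN}, its torus contains a circle that acts semi-freely, with two isolated fixed points and a fixed sphere between them. Informally, $g_{\rm ALF}$ is the quotient of the Taub--NUT metric by $\Z_3$, with the singular point resolved by three collinear Gibbons--Hawking centres, and with the middle centre replaced by a body that is not hyperk\"ahler. Such a body is needed, since the curvature at the singular point obstructs a purely hyperk\"ahler resolution \cite{Biq,OzII}. We place many centres on a circle instead. This reverses the sign of the obstruction, so the body in the middle must have negative mass. The Atiyah--Hitchin manifold has negative mass, and it fits if the group is dihedral. The small parameter is the inverse of the number of centres.

Several ingredients come from earlier work. Gluing Atiyah--Hitchin manifolds into collapsed Gibbons--Hawking spaces was proposed by Sen \cite{Sen} and carried out by Foscolo \cite{Fos}; there all pieces have the same orientation and the result is hyperk\"ahler. Brendle and Kapouleas glued Eguchi--Hanson spaces of both orientations and found an obstruction \cite{BK}. The obstruction that we balance is the one found by Biquard \cite{Biq} and extended by Ozuch \cite{OzII,OzInt}, and we write it with a tensor studied by Biquard and Hein \cite{BH}. Near the ring the geometry is that of the Ooguri--Vafa metric \cite{GW}, and the linear estimate is proved by blow-up, in the manner of \cite{HSVZ}. For compact manifolds, Ozuch has recently constructed positive Einstein metrics with unbounded second Betti number \cite{OzPos}. The new points here are the balanced configuration and the control of the equation as the number of centres tends to infinity.

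\emph{Overview of this paper.} Section~\ref{sec:background} describes the model spaces, states the detailed theorem, and outlines its proof. Section~\ref{sec:approx} builds approximate solutions, and Section~\ref{sec:reduction} reduces the Einstein equation to one scalar equation. This equation is solved in Section~\ref{sec:balance}, and Killing fields are excluded in Section~\ref{sec:killing}. Section~\ref{sec:outlook} lists open questions. The appendices treat decay on the model spaces (Appendix~\ref{app:decay}) and the linear estimate (Appendix~\ref{app:linear}).

\section{Background}\label{sec:background}
\subsection{The linearised equation}
For a metric $g$, a symmetric $2$-tensor $h$, and a $1$-form $\xi$, let $\beta h=-\Div h+\frac12d\tr h$, let $\delta^*\xi$ be the symmetric part of $\nabla\xi$, and let $L$ be one half of the Lichnerowicz Laplacian. We write $\Ric'$ for the linearisation of the Ricci tensor. Then \cite[Ch.~1]{Besse}
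\begin{equation}\label{eq:ident}
\begin{gathered}
\Ric'h=Lh-\delta^*\beta h,\qquad \beta\Ric=0,\\
2\beta\delta^*\xi=\nabla^*\nabla\xi-\Ric(\xi),\qquad 2\tr Lh=\nabla^*\nabla\tr h .
\end{gathered}
\end{equation}
If $g$ is Ricci-flat, then $\beta\Ric'h=0$ and $2L\nabla^2f=\nabla^2(\nabla^*\nabla f)$ for functions $f$.

If $g$ is hyperk\"ahler, its parallel self-dual forms $\omega_1,\omega_2,\omega_3$ trivialise the second factor of $S^2_0T^*=\Lambda^-\otimes\Lambda^+$. A symmetric $2$-tensor is then a function together with three anti-self-dual $2$-forms. With $D=d+d^*$ acting on each of these,
\begin{equation}\label{eq:DD}
2L=D^2 .
\end{equation}

\subsection{Circle-invariant metrics}\label{subsec:GH}
On a domain in $\R^3$ let $V$ be a positive function and $W$ a harmonic one. Let $\vartheta=d\tau+A$ with $dA=*dW$, and put
\[
\mathsf g(V,\vartheta)=V|dx|^2+V^{-1}\vartheta^2 .
\]
We use the coframe $e^0=V^{-1/2}\vartheta$, $e^i=V^{1/2}dx_i$, and write $\partial$ and $\Delta_E=\sum\partial_i^2$ for the Euclidean gradient and Laplacian. The formulas for a Riemannian submersion give
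\begin{equation}\label{eq:ric}
\begin{gathered}
\Ric_{00}=\frac{\Delta_EV}{2V^2}+\frac{|\partial W|^2-|\partial V|^2}{2V^3},\qquad
\Ric_{0i}=\pm\frac{(\partial V\times\partial W)_i}{V^3},\\
\Ric_{ij}=\frac{\partial_iW\partial_jW-\partial_iV\partial_jV}{2V^3}-\Ric_{00}\delta_{ij},\qquad
\tr\Ric=-\frac{\Delta_EV}{V^2}+\frac{|\partial V|^2-|\partial W|^2}{2V^3}.
\end{gathered}
\end{equation}
The sign of $\Ric_{0i}$ is not needed. For $V=W$ this is the Gibbons--Hawking metric \cite{GH}, which is hyperk\"ahler with $\omega_i=dx_i\wedge\vartheta+V*dx_i$.

For an integer $k\ge1$ let $\theta_k$ be the connection with $d\theta_k=*d\frac k{2|y|}$ on the circle bundle of degree $k$ over $\R^3\setminus\{0\}$. We use the Taub--NUT metric on $\R^4$ and a metric of negative mass on $\{|y|>1\}$,
\[
g_{\rm TN}=\mathsf g\Bigl(1+\frac1{2|y|},\theta_1\Bigr),\qquad g_-=\mathsf g\Bigl(1-\frac1{|y|},\theta_2\Bigr).
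\]
For $g_-$ we have $d\vartheta=-*dV$, so $g_-$ is hyperk\"ahler for the orientation opposite to that of the $\omega_i$.

The metric $g_E=\mathsf g(\frac1{2|x|},\frac1k\theta_k)$ is the flat metric on $(\R^4\setminus\{0\})/\Z_k$, with the radius $r=(2|x|)^{1/2}$. In terms of $\sigma_i=r^{-1}\omega_i(\partial_r,\cdot)$ it is $dr^2+r^2\sum\sigma_i^2$. Let $SU(2)$ be the group of rotations of $\R^4$ that fix the $\omega_i$, and hence the $\sigma_i$. It contains the circle generated by $\partial_\tau$. For $t>0$ put
\[
\hat g_t=dr^2+4\ell^2P\,(\sigma_1^2+\sigma_2^2)+P^{-1}\sigma_3^2,\qquad P=t+\frac1{2\ell},\qquad r=\int_0^\ell P^{1/2}\,d\ell .
\]
This is a copy of $t^{-1}g_{\rm TN}$ on $\R^4$. Its circle fibres are not the orbits of $\partial_\tau$, and $SU(2)$ acts on its base $\R^3$ through $SO(3)$. From $r^2=2\ell(1+\frac23t\ell+\dots)$ we obtain, for bounded $tr^2$,
\begin{equation}\label{eq:H}
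\hat g_t=g_E+tH+O(t^2r^4),\qquad H=\tfrac23r^4(\sigma_1^2+\sigma_2^2-2\sigma_3^2).
\end{equation}
The tensor $H$ is trace-free and divergence-free for $g_E$.

\subsection{Results from the literature}
The automorphisms of the bundle of degree $2$ that cover an element of $O(3)$ and preserve $\pm\theta_2$ form the group $SO(3)\times O(2)$. Here $SO(2)$ rotates the fibres, and the reflections in $O(2)$ are the lifts of $y\mapsto-y$. Let $\iota$ be one of these reflections and $\nu$ the half-turn of the fibres. The centraliser of $\iota$ is $SO(3)\times\{1,\nu,\iota,\nu\iota\}$.

\begin{theorem}[{\cite{AH,GM}; see also \cite[\S3]{Fos}}]\label{thm:AH}
There is a complete hyperk\"ahler manifold $(X_{\rm AH},g_{\rm AH})$, homotopy equivalent to $S^2$, whose end is the quotient by $\iota$ of the end of $g_-$. The difference $g_{\rm AH}-g_-$ decays exponentially with all derivatives. The action of $SO(3)$ extends isometrically to $X_{\rm AH}$, and $\nu$ extends to an automorphism of the hyperk\"ahler structure.
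\end{theorem}

This is the simply connected double cover of the moduli space of centred monopoles of charge two, and $\nu$ is the deck transformation. We call it the Atiyah--Hitchin manifold.

\begin{theorem}[{\cite[\S4.2]{Hit}}]\label{thm:Hit}
For $g_{\rm TN}$ and for $g_{\rm AH}$, the space of $L^2$ harmonic forms is spanned by one anti-self-dual $2$-form. For $g_{\rm AH}$ this form changes sign under $\nu$.
\end{theorem}

Appendix~\ref{app:decay} deduces the following.

\begin{lemma}\label{lem:kernel}
Let $Lh=0$ and $|h|\le C|y|^{-a}$ at infinity, for some $a>0$. For $g_{\rm TN}$, the tensor $h$ is a linear combination of the Hessians $\nabla^2y_i$. These are linearly independent, of size $O(|y|^{-2})$, and annihilated by $D$. For $g_{\rm AH}$, if $\nu^*h=h$, then $h=0$.
\end{lemma}

\subsection{The main result}
Let $\Gamma_n\subset SU(2)$ be the binary dihedral group of order $4n$.

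\begin{theorem}\label{thm:main}
There is $n_0$ such that for every $n\ge n_0$ there is a complete Ricci-flat $4$-manifold $(M_n,g_n)$ with the following properties.
\begin{enumerate}[leftmargin=*,label=\textup{(\alph*)}]
\item $M_n$ is simply connected and $b_2(M_n)=n$. Outside a compact set it is the complement of a ball in $\R^4/\Gamma_n$, and for some $t_n>0$
\[
|\nabla^k(g_n-\hat g_{t_n})|\le C_{n,k}\,r^{-1-k},\qquad k\ge0,
\]
with norms and derivatives of $\hat g_{t_n}$. In particular the curvature is in $L^2$.
\item Every Killing field on an open subset of $M_n$ vanishes, and the isometry group is finite.
\item The holonomy group is $SO(4)$, and no non-empty open subset has an integrable complex structure compatible with $g_n$.
\end{enumerate}
\end{theorem}

For the proof we put $\ep=1/(2n)$ and glue a ring of radius $1$ between $g_{\rm AH}$ and $\hat g_t$, with $t$ comparable to $\ep$. On tensors invariant under a finite group, $L$ is invertible up to one direction, which corresponds to the radius of the ring. So the Einstein equation can be solved up to one real number $\lambda(t)$. To leading order $\lambda(t)$ is a positive multiple of $\ep-t$. The first term comes from the Atiyah--Hitchin manifold and the second from the curvature of $\hat g_t$ at the origin, and $\lambda$ has a zero.

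The centres accumulate on a circle, which has codimension two in $\R^3$, and this causes two difficulties. First, the Laplacian has no suitable range of weights in codimension two. We avoid this by estimating the two first-order factors in \eqref{eq:DD} separately. Second, the direct bound for the quadratic error near the centres is larger than the leading term of $\lambda$. We improve it with the Bianchi identity.

\section{The approximate metrics}\label{sec:approx}
From now on $N=2n-2$, $\ep=1/(N+2)$, and $t\in[\ep/2,2\ep]$, and $N$ is large. Constants do not depend on $N$ or $t$, and $a\asymp b$ means $C^{-1}b\le a\le Cb$. Estimates of tensors written with $O(\cdot)$ include the corresponding scale-invariant estimates of all derivatives. We fix a smooth function $\zeta\colon[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$.

\subsection{The ring}
Let $\cC$ be the unit circle in the plane $x_3=0$, and let $p_0=(1,0,0),p_1,\dots,p_{N-1}$ be equally spaced points on it, the \emph{centres}. Put
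\[
U=\sum_j\frac\ep{2|x-p_j|},\qquad V=U+\frac\ep{|x|}.
\]
Over $\R^3\setminus\{0,p_0,\dots,p_{N-1}\}$ there is a circle bundle with a connection $\theta$ such that $\vartheta=\ep\theta$ satisfies $d\vartheta=*dV$. Adding one point over each centre, again called $p_j$, gives a manifold $Y$ with the smooth hyperk\"ahler metric $g_Y=\mathsf g(V,\vartheta)$.

Near the origin $U=v_0+O(|x|^2)$, where $v_0=N\ep/2\to\frac12$. Radial integration of $*dU$ gives a primitive $A_0=O(|x|^2)$, and we may write $\vartheta=\ep\theta_2+A_0$. For $|x|\ge2$ we have $V=\frac1{2|x|}+O(|x|^{-3})$. Radial integration from infinity gives $\vartheta=\ep\theta_{N+2}+A_\infty$, where $A_\infty$ has Euclidean size $O(|x|^{-3})$. Hence
\begin{equation}\label{eq:ALE}
g_Y=g_E+O(r^{-4})\qquad(|x|\ge2).
\end{equation}

Let $\mathcal G\subset O(3)$ be the symmetry group of the set of centres. It contains $-1$, since $N$ is even. The base of the bundle is simply connected, so every $\gamma\in\mathcal G$ has a lift with $\gamma^*\theta=(\det\gamma)\theta$, unique up to the circle action. The lifts are isometries of $Y$, and they preserve $\theta_2$ and $\theta_{N+2}$ up to sign, because radial integration is equivariant. Fix a lift $\iota$ of $-1$. Near the origin it is a reflection in $O(2)$, so it is an involution, and it acts freely on $Y$. Let $\cH$ be the group of lifts that commute with $\iota$. It is finite and contains $\nu$. It maps onto $\mathcal G$, since any two lifts of $-1$ are conjugate under the circle action.

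The involution $\iota$ fixes the $\omega_i$ and reverses $\partial_\tau$. So the end of $Y/\iota$ is the end of $\R^4/\Gamma_n$. Every element of $\cH$ preserves $g_E$, $r$, and $\pm\omega_3$ there, and therefore preserves $\hat g_t$.

\subsection{The gluing}
We reverse the sign of the pole of $V$ at the origin without changing the bundle. Put
\begin{equation}\label{eq:flip}
\tilde g=\mathsf g(V+\ep f_0,\vartheta),\qquad f_0=-\frac{2\zeta(8|x|)}{|x|}.
\end{equation}
Then $\tilde g=g_Y$ for $|x|\ge\frac14$. For $|x|\le\frac18$ we have $V+\ep f_0=U-\ep/|x|$, and in the coordinate $y=v_0x/\ep$
\begin{equation}\label{eq:match}
\tilde g=\ep^2v_0^{-1}g_-+O(|x|^2)\qquad(|y|\ge2).
\end{equation}
Let $M=M_n$ be obtained from $Y/\iota$ by replacing $\{|x|\le\ep^{1/2}\}$ by the corresponding compact part of $X_{\rm AH}$. Define a metric on $M$ by
\[
\bar g=\begin{cases}
\zeta(\ep^{-1/2}|x|)\,\ep^2v_0^{-1}g_{\rm AH}+\bigl(1-\zeta(\ep^{-1/2}|x|)\bigr)\tilde g,&|x|\le2,\\[2pt]
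g_E+\zeta(\ep^{1/2}r)(g_Y-g_E)+\bigl(1-\zeta(|x|/2)\bigr)(\hat g_t-g_E),&|x|\ge2,
\end{cases}
\]
where the first line means $\ep^2v_0^{-1}g_{\rm AH}$ on the inserted part. It is complete, equals $g_Y$ for $\frac14\le|x|\le2$, and equals $\hat g_t$ for $r\ge2\ep^{-1/2}$. By Theorem~\ref{thm:AH}, $\cH$ acts on $(M,\bar g)$ by isometries. We call a tensor \emph{invariant} if $\cH$ preserves it, and we lift tensors from $M$ to $Y$ without comment.

\begin{lemma}\label{lem:top}
$M$ is simply connected, and $b_2(M)=n$.
\end{lemma}
\begin{proof}
The part $Y^\circ=\{|x|\ge\ep^{1/2}\}$ of $Y$ is simply connected, since its base is and the fibre contracts at a centre. Its boundary is connected, so $\pi_1(Y^\circ/\iota)=\Z_2$ is generated by a loop in the boundary. This loop contracts in $X_{\rm AH}$. Next, $\chi(M)=\frac12\chi(Y^\circ)+\chi(S^2)=\frac N2+2=n+1$. Finally $b_3(M)=0$, because $M$ is simply connected and has one end.
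\end{proof}

\subsection{Scales and limits}\label{subsec:limits}
Let $\rho=\min_j|x-p_j|$ and $\cU=\{\rho<\frac12\}$. Let $v$ be the value of $V-\ep/(2|x-p_0|)$ at $p_0$, and put $s_*=\ep v^{-1/2}$. Comparing the sums with integrals gives $v\asymp\log N$ and, on $\cU$,
\begin{equation}\label{eq:Vring}
V\asymp\log\frac1{\rho+\ep}+\frac\ep\rho,\qquad \rho^k|\partial^kV|\le C_k\Bigl(1+\frac\ep\rho\Bigr)\quad(k\ge1).
\end{equation}
Choose an invariant, uniformly Lipschitz function $s$ on $M$, independent of $t$, with
\[
s\asymp\begin{cases}
\max(|x|,\ep)&\text{for }|x|\le\frac12,\text{ read as $\ep$ on the core of }X_{\rm AH},\\
s_*&\text{for }\rho\le\ep/v,\\
V^{1/2}\rho&\text{for }\ep/v\le\rho\le\frac12,\\
r&\text{elsewhere.}
\end{cases}
\]
Then $s\ge C^{-1}s_*$ and $|\nabla^k\Rm|\le C_ks^{-2-k}$.

\begin{lemma}\label{lem:limits}
Let $N\to\infty$ and $q\in M$ depend on $N$. Along a subsequence, $(M,s(q)^{-2}\bar g,q)$ converges smoothly on compact sets, up to a constant factor, to one of the following.
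\begin{enumerate}[leftmargin=*,label=\textup{(\roman*)}]
\item $g_{\rm TN}$, if $\rho v/\ep$ stays bounded at $q$.
\item The flat metric over $\R^3\setminus Z$, where $Z$ is a non-empty closed subset of a line, if $\rho\to0$ and $\rho v/\ep\to\infty$. In the limit $s/s(q)$ is comparable to the distance from $Z$.
\item The Gibbons--Hawking metric $g_\infty$ over $\R^3\setminus(\cC\cup\{0\})$ with the potential $V_\infty(x)=\frac1{4\pi}\int_\cC|x-p|^{-1}dp$, if $s(q)\asymp1$.
\item $g_{\rm AH}$, if $|x|/\ep$ stays bounded.
\item The flat metric over $\R^3\setminus\{0\}$, if $\ep\ll|x|\ll1$ or $r\gg\ep^{-1/2}$.
\item The flat metric on $\R^4\setminus\{0\}$, if $1\ll r\ll\ep^{-1/2}$.
\item $\hat g_1$ on $\R^4\setminus\{0\}$, if $r\asymp\ep^{-1/2}$.
\end{enumerate}
\end{lemma}

Here we first lift to $Y$, or to $\R^4$ if $r\to\infty$, except in case (iv). In the cases (ii), (iii), and (v) a circle fibre collapses. Convergence is then meant on local covers on which the fibre is unwrapped. A limit of tensors is invariant along the fibre, so its components in the coframe $e^0,\dots,e^3$ are functions on the base.

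\begin{proof}
In case (i) put $y=v(x-p_j)/\ep$. By \eqref{eq:Vring} applied to the other centres, $V/v-1-\frac1{2|y|}$ is harmonic and tends to zero on compact sets. So $s_*^{-2}g_Y\to g_{\rm TN}$. In case (ii) use the coordinate $(x-x(q))/\rho(q)$. By \eqref{eq:Vring}, $V/V(q)\to1$, and the rescaled length of the fibre, which is comparable to $\ep/(V\rho)$, tends to zero. The set of centres converges to a point, to a periodic subset of a line, or to a line. In case (iii), $V\to V_\infty$. The other cases follow from \eqref{eq:H}, \eqref{eq:ALE}, \eqref{eq:match}, and Theorem~\ref{thm:AH}.
\end{proof}

For a tensor $T$ let $|T|_k(q)$ be its $C^{k,1/2}$ norm on a ball of radius $cs(q)$ in $T_qM$, after pulling back by the exponential map, with each derivative scaled by $s(q)$. For a small fixed $c$, the Schauder estimates hold uniformly in these norms. Put $\mu=\frac1{100}$ and
\[
w=\begin{cases}s^\mu,&s\le1,\\ s^{3/2},&1\le s\le\ep^{-1/2},\\ \ep^{-3/4}(\ep^{1/2}s)^\mu,&s\ge\ep^{-1/2},\end{cases}
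\qquad \|h\|_2=\sup w|h|_2,\qquad \|f\|_0=\sup ws^2|f|_0 .
\]
Note that $w^{-1}\le\ep^{-2\mu}$.

\begin{lemma}\label{lem:error}
We have $ws^2|\Ric(\bar g)|_k\le C_k\ep$. Moreover $\Ric(\bar g)=O(\ep/|x|)$ for $2\ep^{1/2}\le|x|\le\frac14$, and $\Ric(\bar g)=O(\ep r^{-4})$ for $|x|\ge2$.
\end{lemma}
\begin{proof}
For $\ep^{1/2}\le|x|\le2\ep^{1/2}$, the metric differs from a Ricci-flat one by $O(\ep)$, by \eqref{eq:match}. For $2\ep^{1/2}\le|x|\le\frac18$, apply \eqref{eq:ric} with the two functions $U\mp\ep/|x|$. Each component is bilinear in $\partial U=O(|x|)$ and $\partial(\ep/|x|)$, which gives $O(\ep/|x|)$. For $\frac18\le|x|\le4$ we have $\bar g=g_Y+O(\ep)$, with equality on $\cU$.

For $|x|\ge4$ and $r\le\ep^{-1/2}$ we have $\bar g=g_E+a+b$, where $g_E+a=g_Y$ and $g_E+b=\hat g_t$ are Ricci-flat, $a=O(r^{-4})$, and $b=O(\ep r^2)$. Only mixed terms remain in $\Ric(\bar g)$, and they are $O(\ep r^{-4})$. For $\ep^{-1/2}\le r\le2\ep^{-1/2}$ we have $\bar g=\hat g_t+O(r^{-4})$, so $\Ric(\bar g)=O(r^{-6})=O(\ep r^{-4})$. Elsewhere $\bar g$ is Ricci-flat.
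\end{proof}

\subsection{The scaling tensor}
Following \cite{BH}, we describe a change of the radius of the ring by a trace-free Hessian. Put
\[
u=\ep\sum_j|x-p_j|+2\ep|x|,\qquad S=\nabla^2u-g_Y,\qquad K=\zeta(v\rho/\ep)\,S .
\]
The function $u$ is smooth on $Y$, and $\tr\nabla^2u=V^{-1}\Delta_Eu=4$. So $S$ is trace-free and divergence-free for $g_Y$, and $LS=0$. For every symmetric $2$-tensor $T$,
\begin{equation}\label{eq:pair}
\langle T,S\rangle=\Div\bigl(T(\nabla u)-\tfrac12(\tr T)\nabla u\bigr)+\langle\beta T,du\rangle+\tr T .
\end{equation}
The tensor $K$ is supported near the centres, and it is an invariant trace-free tensor on $M$. We integrate over $Y$ with the measure $d\mathfrak v=(2\pi\ep)^{-1}d\mathrm{vol}_{g_Y}$, which is $V\,dx$ on functions of $x$. For $g_\infty$ we use $V_\infty\,dx$, and we write $S_\infty$ for the limit of $S$.

\begin{lemma}\label{lem:S}
\begin{enumerate}[leftmargin=*,label=\textup{(\alph*)}]
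\item $|du|\le C$ on $\cU$. Further, $S=O(1)$ where $\ep\le|x|\le2$ and $\rho\ge\frac18$, and $S=O(r^{-4})$ for $|x|\ge2$.
\item In the limit \textup{(i)} at $p_0$, $(v/\ep)S\to\frac2\pi\nabla^2y_1$. Consequently $|K|_k\le C_k/\ep$ and $\int\langle K,S\rangle\dv\asymp v^{-2}$.
\item $S_\infty=4r^{-4}(dr^2-r^2\sigma_3^2)+O(r^{-6})$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first two bounds of (a) follow from $|\partial u|\le1$ and, near the origin, $|\partial^ku|\le C_k|x|^{2-k}$ for $k\ge1$ and $|x|\ge\ep$.

For (b) let $u'=u-\ep|x-p_0|$. Its gradient at $p_0$ points along the $x_1$-axis and has length $\ep\sum_j\sin(\pi j/N)+2\ep\to2/\pi$. For $|x-p_0|\le\ep$ we have $|\partial^ku'|\le C_kv\ep^{2-k}$, $k\ge2$. Hence $(v/\ep)(u-u(p_0))\to\frac2\pi y_1$ smoothly on compact sets. Also $(v/\ep)g_Y=\ep s_*^{-2}g_Y\to0$. This gives the limit. On the support of $K$ the size of $S$ is therefore $(\ep/v)s_*^{-2}=1/\ep$, and this support has measure comparable to $Ns_*^4/\ep\asymp\ep^2/v^2$.

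For the behaviour at infinity, let $m$ be an even probability measure on the closed unit ball, and form $S$ from $V=\frac12\int|x-p|^{-1}dm$ and $u=\int|x-p|\,dm$. If $m$ is the point mass at $0$, then $u=r^2/2$ and $S=0$. In general, the first corrections to $V$, $\vartheta$, and $u$ have relative order $|x|^{-2}$ and are linear in the second moments of $m$. So $S$ is a term of order $r^{-4}$, linear in these moments, plus $O(r^{-6})$. This completes (a).

If $m$ is carried by $\pm(1,0,0)$, the metric is the Eguchi--Hanson metric. In its standard coordinates, which are asymptotic to ours, it is $F^{-1}dr^2+r^2(F\sigma_1^2+\sigma_2^2+\sigma_3^2)$, with $u=r^2/2$. Here $F=1-4r^{-4}$, since $\min u=1$. The leading term of $S$ is then
\[
4r^{-4}\bigl(dr^2+r^2(\sigma_1^2-\sigma_2^2-\sigma_3^2)\bigr).
\]
The second moments of the uniform measure on $\cC$ are the mean of those for $\pm(1,0,0)$ and for $\pm(0,1,0)$. This gives (c).
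\end{proof}

\section{The reduction}\label{sec:reduction}
In this section the Einstein equation near $\bar g$ is reduced to the vanishing of one number. Operators without a subscript belong to $\bar g$. The linear input is proved in Appendix~\ref{app:linear}.

\begin{proposition}\label{prop:linear}
For large $N$ and every invariant $f$ with $\|f\|_0<\infty$ there is a unique pair of an invariant tensor $h$ with $\|h\|_2<\infty$ and a number $\lambda$ such that
\begin{equation}\label{eq:lin}
Lh=f+\lambda K,\qquad \int\langle h,K\rangle\dv=0 .
\end{equation}
It satisfies $\|h\|_2+\|\lambda K\|_0\le\ep^{-4\mu}\|f\|_0$.
\end{proposition}

For $g=\bar g+h$ define $Q$ by
\begin{equation}\label{eq:Q}
\Ric(g)+\delta_g^*\beta h=\Ric(\bar g)+Lh+Q(h).
\end{equation}
By \eqref{eq:ident}, $Q$ vanishes to second order at $h=0$. Where $|h|_2$ and $|h'|_2$ are small,
\begin{equation}\label{eq:Qest}
|Q(h)-Q(h')|_0\le Cs^{-2}(|h|_2+|h'|_2)\,|h-h'|_2 .
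\end{equation}

\begin{proposition}\label{prop:nonlinear}
For large $N$ and each $t\in[\ep/2,2\ep]$ there are a smooth invariant tensor $h$ and a number $\lambda=\lambda(t)$ such that $g=\bar g+h$ and $\xi=\beta h$ satisfy
\begin{equation}\label{eq:red}
\Ric(g)+\delta_g^*\xi=\lambda K,\qquad \|h\|_2\le C\ep^{1-4\mu},\qquad |h|_2\le C\ep^{1-6\mu}.
\end{equation}
The function $\lambda$ is continuous.
\end{proposition}
\begin{proof}
Map $h$ to the solution of \eqref{eq:lin} with $f=-\Ric(\bar g)-Q(h)$. On the ball $\|h\|_2\le\ep^{1/2}$ this map has Lipschitz constant at most $C\ep^{1/2-6\mu}$, by \eqref{eq:Qest}. It sends $0$ to a tensor of norm at most $C\ep^{1-4\mu}$, by Lemma~\ref{lem:error}. So it has exactly one fixed point in the ball, and \eqref{eq:red} holds. The equation is quasilinear elliptic, so $h$ is smooth.

Let $t_i\to t$ with $N$ fixed. A subsequence of the solutions $(h,\lambda)$ converges in $C^2_{\rm loc}\times\R$. The limit is a fixed point for $t$ in the same ball, so it is the solution for $t$. Hence $\lambda$ is continuous.
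\end{proof}

The Bianchi identity bounds the gauge field $\xi$ by $\lambda$.

\begin{lemma}\label{lem:gauge}
We have $w|\xi|_2\le C\ep^{-4\mu}|\lambda|$. In particular, $g$ is Ricci-flat if $\lambda=0$.
\end{lemma}
\begin{proof}
Let $\phi=w^{-1}s^{-2}$. Apply Proposition~\ref{prop:linear} to $f=\frac18\phi\bar g$, and let $F$ be the trace of the solution. Then $\nabla^*\nabla F=\phi$ and $w|F|_2\le C\ep^{-4\mu}$. For the Laplacian of $g$ it follows that
\[
\nabla_g^*\nabla_gF\ge(1-C\ep^{1-10\mu})\phi\ge\tfrac12\phi .
\]
Applying $\beta_g$ to \eqref{eq:red} gives
\[
\nabla_g^*\nabla_g\xi=\Ric(g)(\xi)+2\lambda\beta_gK .
\]
Here $|\Ric(g)|_0\le C\ep^{1-6\mu}s^{-2}$ by Lemma~\ref{lem:error} and \eqref{eq:red}. On the support of $K$ we have $|\beta_gK|_0\le C/(\ep s_*)\le C\phi$. The number $a=\sup w|\xi|$ is finite, and Kato's inequality gives $\nabla_g^*\nabla_g|\xi|_g\le C(\ep^{1-6\mu}a+|\lambda|)\phi$ in the weak sense. Since $\xi$ and $F$ tend to zero at infinity, the maximum principle gives $|\xi|\le C(\ep^{1-6\mu}a+|\lambda|)F$. So $a\le C\ep^{1-10\mu}a+C\ep^{-4\mu}|\lambda|$, which bounds $a$. The Schauder estimates bound the derivatives.
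\end{proof}

\section{The balance: proof of Theorem~\ref{thm:main}(a)}\label{sec:balance}
We compute $\lambda$ by pairing \eqref{eq:red} with $\chi S$, where
\[
\chi=\zeta(\ep^{1/4}|x|)-\zeta(\ep^{-1/4}|x|).
\]
This function equals $1$ on $\cU$, and on its support $|\bar g-g_Y|_2\le C\ep^{3/4}$. In this section inner products belong to $g_Y$. By \eqref{eq:Q},
\begin{equation}\label{eq:three}
\lambda\int\langle K,S\rangle\dv=\int\langle\Ric(\bar g)+Lh+Q(h),\chi S\rangle\dv .
\end{equation}

\subsection{The leading term}
\begin{lemma}\label{lem:lead}
As $N\to\infty$, $\int\langle\Ric(\bar g),\chi S\rangle\dv=16\pi(\ep-t)+o(\ep)$, uniformly in $t$.
\end{lemma}
\begin{proof}
The integrand is supported in $\{|x|\le\frac14\}\cup\{|x|\ge2\}$. After division by $\ep$, Lemmas~\ref{lem:error} and~\ref{lem:S}(a) allow us to pass to the limit $g_\infty$ by dominated convergence.

On the inner part $\ep^{-1}\Ric(\bar g)\to T$, where $T$ is the linearised Ricci tensor of $g_\infty$ for the variation $f_0$ of $V_\infty$ with $\vartheta$ fixed; see \eqref{eq:flip}. So $\beta T=0$ and $T=O(1/|x|)$. By \eqref{eq:ric},
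\[
V_\infty\tr T=-\sum_i\partial_i\bigl(V_\infty^{-1}\partial_if_0\bigr).
\]
Integrate \eqref{eq:pair} over $\{|x|\ge\eta\}$ and let $\eta\to0$. The divergence term in \eqref{eq:pair} contributes nothing in the limit. Since $f_0=-2/|x|$ near the origin and $V_\infty(0)=\frac12$,
\[
\int\langle T,S_\infty\rangle\dv=\lim_{\eta\to0}\int_{|x|=\eta}V_\infty^{-1}\,\frac2{\eta^2}\,dA=16\pi .
\]

On the outer part $t^{-1}\Ric(\bar g)\to\Ric'\tilde H$ by \eqref{eq:H}, where $\tilde H=(1-\zeta(|x|/2))H$ and the linearisation is at $g_\infty$. As $LS_\infty=0$ and $\Div S_\infty=0$, Green's formula and \eqref{eq:ident} give
\[
\int_{r\le R}\langle\Ric'\tilde H,S_\infty\rangle\dv
=\int_{r=R}\Bigl(\tfrac12\langle H,\nabla_{\mathbf n}S_\infty\rangle-\tfrac12\langle\nabla_{\mathbf n}H,S_\infty\rangle-S_\infty(\beta H,\mathbf n)\Bigr),
\]
with $\mathbf n$ the outer normal. By \eqref{eq:ALE}, $\beta H=O(r^{-3})$, so the last term disappears as $R\to\infty$. To leading order $\nabla_{\mathbf n}H=2H/r$ and $\nabla_{\mathbf n}S_\infty=-4S_\infty/r$, and Lemma~\ref{lem:S}(c) gives $\langle H,S_\infty\rangle=\frac{16}3r^{-2}$. The integrand is thus $-16R^{-3}(1+o(1))$. In our normalisation the boundary has area $2\pi^2R^3\ep/(2\pi\ep)=\pi R^3$ to leading order. So the limit is $-16\pi$.
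\end{proof}

\subsection{The error terms}
\begin{lemma}\label{lem:errs}
$\int\langle Lh+Q(h),\chi S\rangle\dv=O(\ep^{6/5}+\ep^{1/2}|\lambda|)$.
\end{lemma}
\begin{proof}
Let $L_Y$ be the operator of $g_Y$. By Lemma~\ref{lem:S}(a),
\begin{equation}\label{eq:Sint}
\int_{\rho\ge1/8}s^{-2}\chi|S|\dv\le C .
\end{equation}
The tensor $(L-L_Y)h$ vanishes on $\cU$ and is bounded by $C\ep^{3/4}s^{-2}|h|_2$ on the support of $\chi$. It contributes $O(\ep^{7/4-6\mu})$. Next, $\int\langle L_Yh,\chi S\rangle\dv=\int\langle h,L_Y(\chi S)\rangle\dv$, and $L_Y(\chi S)$ is supported where $d\chi\ne0$. The shell $|x|\asymp\ep^{1/4}$ contributes at most $C\|h\|_2\,\ep^{(1-\mu)/4}$, and the shell $r\asymp\ep^{-1/8}$ at most $C\|h\|_2\,\ep^{7/16}$. Both are $O(\ep^{6/5})$.

Write $Q=Q(h)$, so that $|Q|\le C\ep^{2-12\mu}s^{-2}$, and let $\chi_1=\zeta(8\operatorname{dist}(x,\cC))$. By \eqref{eq:Sint}, the pairing of $Q$ with $(\chi-\chi_1)S$ is $O(\ep^{2-12\mu})$. For the pairing with $\chi_1S$ we use \eqref{eq:pair} and $|du|\le C$:
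\begin{equation}\label{eq:Qring}
\Bigl|\int\langle Q,\chi_1S\rangle\dv\Bigr|\le C\int_\cU\bigl(|Q|+|\beta Q|\bigr)\dv .
\end{equation}
On $\cU$ the metric $\bar g$ is Ricci-flat, and $Q=\Ric(g)-\Ric'h+(\delta_g^*-\delta^*)\xi$. The identities $\beta\Ric'h=0$ and $\beta_g\Ric(g)=0$ give
\[
\beta Q=(\beta-\beta_g)\Ric(g)+\beta\bigl((\delta_g^*-\delta^*)\xi\bigr).
\]
By Lemma~\ref{lem:gauge}, $|\xi|_2\le C\ep^{-6\mu}|\lambda|$. Since $\Ric(g)=\lambda K-\delta_g^*\xi$ and $|K|_1\le C/s$, also $|\Ric(g)|_1\le C\ep^{-6\mu}|\lambda|/s$. Therefore
\[
|\beta Q|\le C|h|_2\,\ep^{-6\mu}|\lambda|s^{-2}\le C\ep^{1-12\mu}|\lambda|s^{-2}.
\]
Finally $\int_\cU s^{-2}\dv\le C\int_\cU\rho^{-2}dx\le C\log N$. So \eqref{eq:Qring} is at most $C(\ep^{2-12\mu}+\ep^{1-12\mu}|\lambda|)\log N$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(a)}
By \eqref{eq:three} and the last two lemmas,
\[
\lambda(t)\Bigl(\int\langle K,S\rangle\dv+O(\ep^{1/2})\Bigr)=16\pi(\ep-t)+o(\ep).
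\]
For large $N$ the bracket is positive, because the integral is comparable to $(\log N)^{-2}$. Hence $\lambda(\ep/2)>0>\lambda(2\ep)$, and $\lambda$ vanishes at some $t_n$. By Lemma~\ref{lem:gauge}, the metric $g_n=\bar g+h$ for $t=t_n$ is Ricci-flat. It is complete, since it is uniformly equivalent to $\bar g$.

Now $Lh+Q(h)=-\Ric(\bar g)$, so Lemma~\ref{lem:error} and elliptic regularity give
\begin{equation}\label{eq:hk}
w|h|_k\le C_k\ep^{1-4\mu},\qquad k\ge0 .
\end{equation}
Fix $n$ and lift the end to $\R^4$. If $h=O(r^{-a})$ with $0<a<1$, then $\nabla^*\nabla h=O(r^{-2-2a})$ for the metric $\hat g_{t_n}$. For $a\ne\frac12$, Lemma~\ref{lem:decay} improves the exponent to $\min(2a,1)$. Starting from $a=\mu$, seven steps give $h=O(r^{-1})$. The curvature is then $O(r^{-3})$ and the volume growth is cubic. The topology is given by Lemma~\ref{lem:top}.\qed

\section{Killing fields: proof of Theorem~\ref{thm:main}(b),(c)}\label{sec:killing}
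By \eqref{eq:hk}, Lemma~\ref{lem:limits} also holds for $g_n$. The limit $g_\infty$ has two Killing fields, the rotation of the fibres and the rotation along the ring. The first is reversed by $\iota$, and the second would move the centres.

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(b)}]
An Einstein metric is real-analytic \cite[Thm.~5.26]{Besse}. On a simply connected real-analytic Riemannian manifold, every germ of a Killing field extends to a global one \cite{Nom}. So it suffices to exclude global Killing fields.

Suppose that $g_n$ has a Killing field $X_n\ne0$ for infinitely many $n$. Normalise it by $|X_n|+|\nabla X_n|=1$ at a point over $(0,0,1)$. Along a curve, $(X_n,\nabla X_n)$ solves a linear differential equation whose coefficients are given by the curvature. So a subsequence converges smoothly, over compact subsets of $\R^3\setminus(\cC\cup\{0\})$, to a Killing field $X\ne0$ of $g_\infty$ that commutes with $\partial_\tau$. It preserves $|\partial_\tau|^2=V_\infty^{-1}$ and the quotient metric $V_\infty|dx|^2$. Its projection is therefore a Euclidean Killing field that preserves $V_\infty$. Hence the projection is $c\,\partial_\varphi$, where $\varphi$ is the angle about the $x_3$-axis.

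The curvature of $g_{\rm TN}$ is non-zero at the origin and tends to zero at infinity. The flow of $X_n$ preserves $|\Rm|$, so by Lemma~\ref{lem:limits}(i) the orbit of $p_0$ stays within distance $Cs_*$ of $p_0$. The flow thus changes the distance from $p_0$ by at most $Cs_*\to0$. On $\cU$ we have $C^{-1}\le V\le1/(2\rho)$. So for small $\eta>0$, a point over $(1+\eta,0,0)$ has distance at most $C\eta^{1/2}$ from $p_0$, while the points over a neighbourhood of $(0,1+\eta,0)$ have distance at least $C^{-1}$ from $p_0$ in $M$. If $c\ne0$, then for large $n$ the flow at time $\pi/(2c)$ takes the first point into the second set. This is impossible for small $\eta$, so $c=0$.

Thus $X=f\partial_\tau$, and the Killing equation makes $f$ constant. The lift of $X_n$ is preserved by $\iota$, which reverses $\partial_\tau$, so $f(-x)=-f(x)$. Hence $X=0$, a contradiction.

The isometry group is therefore discrete. It is compact, because it preserves the compact set on which $|\Rm|$ is maximal. So it is finite.
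\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(c)}]
The limits (i) and (iv) are non-flat and hyperk\"ahler for opposite orientations (\S\ref{subsec:GH}). So for large $n$ neither half $W^\pm$ of the Weyl curvature of $g_n$ vanishes identically. By analyticity, neither vanishes on an open set. A simply connected non-flat Ricci-flat $4$-manifold has holonomy $SU(2)$ or $SO(4)$ \cite[Ch.~10]{Besse}, and $SU(2)$ is now excluded.

Suppose that $g_n$ is Hermitian on an open set, and use the complex orientation there. Then $W^+$ has a repeated eigenvalue \cite{AG}. By Derdzi\'nski's theorem \cite{Der}, where $W^+\ne0$ the metric $|W^+|^{2/3}g_n$ is K\"ahler, with a complex structure $J$, and $J\nabla|W^+|^{-1/3}$ is a Killing field of $g_n$. It vanishes by (b), so $|W^+|$ is locally constant. Then $g_n$ is locally K\"ahler and Ricci-flat, so $W^+=0$, a contradiction.
\end{proof}

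\section{The way forward}\label{sec:outlook}
The proof gives no value for $n_0$, since its estimates come from compactness arguments. It is natural to ask whether the family continues to small $n$.

The dihedral group is needed to insert the Atiyah--Hitchin manifold, whose negative mass gives the term $16\pi\ep$ in Lemma~\ref{lem:lead} its sign. For a cyclic group we know of no substitute. It remains possible that every simply connected non-hyperk\"ahler instanton with an AF end, or with an ALF end over a lens space, is toric. Theorem~\ref{thm:A} shows that a proof would have to use the group at infinity.

The construction says nothing about non-hyperk\"ahler ALE instantons. It solves the equation $\lambda=0$ by varying the ratio between the size of the ring and the length of the circle at infinity, and an ALE end has no such length. Finally, our metrics still have a finite group of isometries, and we do not know whether an instanton with holonomy $SO(4)$ can have none.

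\appendix
\section{Decay on the model spaces}\label{app:decay}
\begin{lemma}\label{lem:decay}
On the end of $g_{\rm TN}$ or $g_-$, let $T$ be a tensor with $T=O(|y|^{-a})$ and $\nabla^*\nabla T=O(|y|^{-2-b})$, where $0<a<b\le a+1$, $b<2$, and $b\ne1$. Then each component of $T$ in the coframe $e^0,\dots,e^3$ is $c/|y|+O(|y|^{-b})$ with a constant $c$.
\end{lemma}
\begin{proof}
The connection forms are $O(|y|^{-2})$, so each component $f$ satisfies $\nabla^*\nabla f=O(|y|^{-2-b})$. The fibres have bounded length, and $\partial_\tau^kf=O(|y|^{-k})$ for all $k$. So $f$ differs from its average $\bar f$ over the fibres by a function that decays faster than every power of $|y|$. The average tends to zero and satisfies $\Delta_E\bar f=O(|y|^{-2-b})$. The claim follows from the expansion of the Newtonian potential in $\R^3$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:kernel}]
We may assume $a<1$. Elliptic estimates give $h=O(|y|^{-a})$. For $g_{\rm AH}$ we work on the double cover of the end, where the exponentially small difference from $g_-$ does not matter. The trace of $h$ is harmonic and decays, so it vanishes. Let $\eta$ be one of the three anti-self-dual components of $h$, so that $D^2\eta=0$ by \eqref{eq:DD}.

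The curvature is $O(|y|^{-3})$. Lemma~\ref{lem:decay} with $b=a+1$ gives $\eta=O(|y|^{-1})$, and a second application gives $\eta=\eta_0/|y|+O(|y|^{-7/4})$, where $\eta_0$ has constant components. Integration by parts now shows that $d\eta=0$. To leading order this says $d|y|\wedge\eta_0=0$, so $\eta_0=0$. Hence $\eta\in L^2$.

By Theorem~\ref{thm:Hit}, the decaying solutions form a space of dimension at most $3$, and for $g_{\rm AH}$ all of them change sign under $\nu$. For $g_{\rm TN}$ the functions $y_i$ are harmonic, so their Hessians are solutions. They are $O(|y|^{-2})$, and they are linearly independent because $g_{\rm TN}$ has no non-zero parallel vector field.
\end{proof}

\section{The linear estimate}\label{app:linear}
This appendix proves Proposition~\ref{prop:linear}. On $\cU$ the metric $\bar g$ is exactly hyperk\"ahler, so \eqref{eq:DD} holds there. Let $\|f\|_0'$ be the norm $\|f\|_0$ with the weight $ws^2$ replaced on $\cU$ by $s^{2-2\mu}$, and put
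\[
\|h\|_2'=\|h\|_2+\sup_\cU s^{1-2\mu}|Dh|_1 .
\]
Then $C^{-1}\|f\|_0\le\|f\|_0'\le Cs_*^{-3\mu}\|f\|_0$. These weights let $h$ and $Dh$ grow near the ring, but more slowly than $s^{-1}$. Such singularities are removable for a first-order operator in codimension two. Let $M_R$ be $M$ with $\{r>R\}$ removed, and $M_\infty=M$.

\begin{lemma}\label{lem:apriori}
Let $N$ be large and $\ep^{-1}\le R\le\infty$. Let $h$ be an invariant solution of \eqref{eq:lin} on $M_R$ with $\|h\|_2<\infty$ that vanishes on $\partial M_R$. Then $\|h\|_2'+\|\lambda K\|_0'\le C\|f\|_0'$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence with $N\to\infty$, $\|h\|_2'+\|\lambda K\|_0'=1$, and $\|f\|_0'\to0$. The Schauder estimates for $L$, and for $D$ applied to $Dh$, give
\[
\|h\|_2'\le C\Bigl(\|f\|_0'+\|\lambda K\|_0'+\sup w|h|+\sup_\cU s^{1-2\mu}|Dh|\Bigr).
\]
So it suffices to show that $\|\lambda K\|_0'\to0$, and that for every sequence of points $q$ the limit of $w(q)h$ vanishes, as does the limit of $s(q)^{1-2\mu}Dh$ if $q\in\cU$. Here tensors are rescaled together with the metric so that their pointwise norms are kept. The limits exist along subsequences, in $C^2_{\rm loc}$ and $C^1_{\rm loc}$ respectively, and we call them $h_\infty$ and $\alpha_\infty$. We go through the cases of Lemma~\ref{lem:limits}.

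\emph{Case} (i). By symmetry we may work at $p_0$. By Lemma~\ref{lem:S}(b),
\[
D\alpha_\infty=\lambda_\infty\zeta(|y|)\nabla^2y_1,\qquad |\alpha_\infty|\le C(1+|y|)^{-1+2\mu},
\]
where $|\lambda_\infty|\asymp\lim\|\lambda K\|_0'$. Pair this equation with $\nabla^2y_1$ and integrate by parts. By Lemma~\ref{lem:kernel}, the boundary term at $|y|=T$ is $O(T^{-1+2\mu})$, and there is no interior term. So $\lambda_\infty=0$. Since we may always take $q=p_0$, this proves $\|\lambda K\|_0'\to0$, and $Lh_\infty=0$ in all cases.

Now $\alpha_\infty$ consists of harmonic forms of odd degree on a Ricci-flat manifold. Their norms are subharmonic and decay, so $\alpha_\infty=0$. By Lemma~\ref{lem:kernel}, $h_\infty=\sum c_i\nabla^2y_i$. The reflections in the planes $x_2=0$ and $x_3=0$ fix $p_0$ and lift to $\cH$, so $c_2=c_3=0$. The orthogonality in \eqref{eq:lin} gives $c_1=0$.

\emph{Case} (ii). We have $D\alpha_\infty=0$. Also $Dh_\infty=0$, since $s^{1+\mu}|Dh|\le s^{3\mu}\to0$. So both limits solve a first-order system with constant coefficients on $\R^3\setminus Z$. They are bounded by $C\operatorname{dist}(\cdot,Z)^{-a}$, with $a=1-2\mu$ and $a=\mu$. A cutoff at distance $\eta$ from a line that contains $Z$ produces an error $O(\eta^{1-a})$ in the weak form of the system. So the system holds on all of $\R^3$, and the components are harmonic. Their means over balls of radius $T$ are $O(T^{-a})$, so they vanish.

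\emph{Case} (iii). The metric $g_\infty$ is smooth over the origin, where $h_\infty=O(|x|^{-\mu})$, so this singularity is removable. Near $\cC$ we have $|h_\infty|\le Cs^{-\mu}$ and $|Dh_\infty|\le Cs^{-1+2\mu}$, where $s=V_\infty^{1/2}\rho$ and $\rho$ is now the distance from $\cC$. At infinity $|h_\infty|+r|Dh_\infty|\le Cr^{-3/2}$. Integrate $\langle D^2h_\infty,h_\infty\rangle=0$ by parts. A thin tube around $\cC$ has boundary area comparable to $s$ and contributes $O(s^\mu)$. A large sphere contributes $O(r^{-1})$. Hence $Dh_\infty=0$, and in particular $\alpha_\infty=0$.

The trace of $h_\infty$ is constant and decays, so it vanishes. Each anti-self-dual component has the form $b\wedge\vartheta-V_\infty*b$ with a $1$-form $b$ on $\R^3\setminus\cC$, and its norm is $\sqrt2$ times the Euclidean norm of $b$. It is closed if and only if
\[
db=0,\qquad d*(V_\infty^2b)=0 .
\]
Since $|b|\le C\rho^{-\mu}$, the period of $b$ around $\cC$ vanishes, and $b=d\psi$ with $\psi$ bounded near $\cC$. At infinity $|b|\le C|x|^{-3/4}$ and $|\psi|\le C|x|^{1/4}$. Multiply the second equation by $\psi$ and integrate by parts. The boundary terms are $O(\rho^{1-\mu}\log^2\rho)$ and $O(|x|^{-1/2})$. So $\int V_\infty^2|b|^2dx=0$, and $h_\infty=0$.

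\emph{Case} (iv). The limit decays like $|y|^{-\mu}$ and is preserved by $\nu$. It vanishes by Lemma~\ref{lem:kernel}.

\emph{Cases} (v) \emph{and} (vi). The components of $h_\infty$ are harmonic. They are bounded by $C|y|^{-\mu}$ on $\R^3\setminus\{0\}$, respectively by $Cr^{-3/2}$ on $\R^4\setminus\{0\}$. The singularity is removable, and the maximum principle gives $h_\infty=0$. As $R\ge\ep^{-1}$, the boundary $\partial M_R$ can survive in the limit only in case (v). The domain is then a punctured ball with zero boundary values, and the same argument applies.

\emph{Case} (vii). The limit is $O(r^{-3/2})$ at the origin, so it extends smoothly, and it is $O(r^{-\mu})$ at infinity. By Lemma~\ref{lem:kernel} it is the Hessian of a linear function on the base of $\hat g_1$. This function is preserved by the limit of the groups $\Gamma_n$, which acts on the base by all rotations about one axis and by half-turns about the axes orthogonal to it. So it is zero.
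\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
For finite $R$, the Dirichlet problem for $L$ on invariant tensors is self-adjoint and elliptic, hence Fredholm of index zero. The map $(h,\lambda)\mapsto(Lh-\lambda K,\int\langle h,K\rangle\dv)$ then has index zero too. It is injective by Lemma~\ref{lem:apriori}, so it is bijective. The estimate does not depend on $R$, and a subsequence of the solutions converges as $R\to\infty$ to a solution on $M$. Uniqueness is the case $R=\infty$ of the lemma. Finally
\[
\|h\|_2+\|\lambda K\|_0\le Cs_*^{-3\mu}\|f\|_0\le\ep^{-4\mu}\|f\|_0
\]
for large $N$, since $s_*\asymp\ep(\log N)^{-1/2}$.
\end{proof}

\end{document}
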